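# Spectral asymptotics for the semiclassical Dirichlet-to-Neumann operator on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a Lipschitz domain in a closed Riemannian manifold of dimension $d$, with Dirichlet-to-Neumann operator $R(\lambda)$ at frequency $\lambda$. We show that, if closed billiard trajectories have measure zero, the number of eigenvalues of $\lambda^{-1}R(\lambda)$ in $[a_1,a_2)$ is
$$\bigl(\kappa(a_2)-\kappa(a_1)\bigr)\operatorname{vol}'(\partial M)\,\lambda^{d-1}+o(\lambda^{d-1}),\qquad -\infty\le a_1<a_2<\infty .$$
Hassell and Ivrii obtained this formula for smooth boundaries. With no dynamical hypothesis, it holds after averaging over frequency windows whose length tends to infinity arbitrarily slowly. For bounded Lipschitz domains in $\mathbb R^d$ we also remove the logarithm from Courant's remainder estimate, and prove Ivrii's two-term Weyl law for Dirichlet, Neumann and Robin conditions.

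## 1. Introduction

Let $X$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$, and let $M\subset X$ be a connected open set with nonempty Lipschitz boundary $\Gamma$. Thus, in suitable smooth coordinates near each boundary point, $M$ is the region above a Lipschitz graph. Examples are the interiors of compact manifolds with smooth boundary, and bounded Lipschitz domains in $\mathbb R^d$, placed in a large flat torus. Write $\Delta\ge0$ for the Laplacian and $n$ for the outward normal.

The Dirichlet-to-Neumann operator $R(\lambda)$ sends the boundary value of a solution of $\Delta u=\lambda^2u$ to $\partial_nu$. Put $R_{\rm scl}(\lambda)=\lambda^{-1}R(\lambda)$. The multiplicity of $a\in\mathbb R$ as an eigenvalue of $R_{\rm scl}(\lambda)$ is the dimension of the space of $u\in H^1(M)$ with
$$\Delta u=\lambda^2u\ \text{ in }M,\qquad \partial_nu=a\lambda u\ \text{ on }\Gamma. \tag{1.1}$$
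We take this as the definition when $\lambda^2$ is a Dirichlet eigenvalue. Let $\mathsf N(\lambda;a_1,a_2)$ be the number of eigenvalues in $[a_1,a_2)$.

For smooth $\Gamma$, Hassell and Ivrii [HI, Theorem 1.2] proved that $\mathsf N(\lambda;a_1,a_2)=O(\lambda^{d-1})$. When periodic billiards have measure zero, they proved
$$\mathsf N(\lambda;a_1,a_2)=\bigl(\kappa(a_2)-\kappa(a_1)\bigr)\operatorname{vol}'(\Gamma)\,\lambda^{d-1}+o(\lambda^{d-1}). \tag{1.2}$$
Here $\operatorname{vol}'$ is surface measure, $\omega_d$ is the volume of the unit ball of $\mathbb R^d$, and
$$\kappa(a)=\frac{\omega_{d-1}}{(2\pi)^{d-1}}\Bigl(-\frac1{2\pi}\int_{-1}^1\frac{a(1-\eta^2)^{(d-1)/2}}{a^2+\eta^2}\,d\eta-\frac14+1_{a>0}(1+a^2)^{(d-1)/2}\Bigr). \tag{1.3}$$
This extends continuously to $a=0$ and $a=-\infty$, with $\kappa(0)=-\kappa(-\infty)=\frac14(2\pi)^{1-d}\omega_{d-1}$.

Their proof uses two-term asymptotics for $\mathsf N_a(\lambda)$, the number of eigenvalues below $\lambda^2$ of $\Delta$ with the boundary condition in (1.1). The value $a=0$ gives the Neumann condition, and $a=-\infty$ will stand for the Dirichlet condition.

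We recall what is known about these counting functions. For smooth boundaries, the remainder $O(\lambda^{d-1})$ in Weyl's law is due to Seeley [See] and the second term to Ivrii [Ivr80]. There are extensions to piecewise smooth boundaries [Vas], and to $C^1$ boundaries with a Dini-type condition [BI, Ivr03]. For general Lipschitz domains, the best remainder we know of is Courant's $O(\lambda^{d-1}\log\lambda)$ [Cou, NS]. For planar Jordan domains, Baur [Bau] has expressed the Dirichlet remainder exactly as a sum of eigenphases.

On Lipschitz domains the second term has been obtained after averaging: by Brown [Br] for the heat trace, and by Frank and Larson [FL1, FL2] for Riesz means, with Dirichlet, Neumann or frequency-independent Robin conditions. Frank and Geisinger [FG] treated eigenvalue sums for the condition (1.1) on $C^1$ domains. The Weyl law for $R(0)$ on Lipschitz domains, an elliptic problem in which billiards play no part, was proved in [KLP, Roz].

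We show that no regularity beyond Lipschitz is needed for the unaveraged counting functions. By a *closed trajectory* we mean a closed broken geodesic in $\overline M$ that meets $\Gamma$ finitely many times per period, possibly never. Each meeting must be transversal, occur at a point of differentiability of $\Gamma$, and obey the law of reflection. The non-periodicity condition is:

**(NP)** The points of $S^*M$ lying on closed trajectories form a set of measure zero.

**Theorem 1.1.** *Let $M\subset X$ have Lipschitz boundary, and let $-\infty\le a_1<a_2<\infty$.*

*(i) There are $C,\lambda_0$ such that $\mathsf N(\lambda;-\infty,a)\le C(1+a_+)^{d-1}\lambda^{d-1}$ for all $a\in\mathbb R$ and $\lambda\ge\lambda_0$.*

*(ii) If (NP) holds, then (1.2) holds as $\lambda\to\infty$.*

*(iii) Without any dynamical assumption,*
$$\lim_{L\to\infty}\limsup_{\lambda\to\infty}\Bigl|\frac1L\int_\lambda^{\lambda+L}\frac{\mathsf N(t;a_1,a_2)}{t^{d-1}}\,dt-\bigl(\kappa(a_2)-\kappa(a_1)\bigr)\operatorname{vol}'(\Gamma)\Bigr|=0 .$$

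We prove this directly on the boundary. With one more geometric argument it yields the two-term asymptotics themselves.

**Theorem 1.2.** *Let $M\subset\mathbb R^d$ be a bounded Lipschitz domain, let $-\infty\le a<\infty$, and put $c_d=(2\pi)^{-d}\omega_d$.*

*(i) We have $\mathsf N_a(\lambda)=c_d\operatorname{vol}(M)\lambda^d+O(\lambda^{d-1})$.*

*(ii) If (NP) holds, then*
$$\mathsf N_a(\lambda)=c_d\operatorname{vol}(M)\lambda^d+\kappa(a)\operatorname{vol}'(\Gamma)\lambda^{d-1}+o(\lambda^{d-1}).$$

**Remark 1.3.** (i) The hemisphere shows that Theorem 1.1(ii) needs a dynamical hypothesis [HI, Remark 1.3(i)]. We do not address Ivrii's conjecture that (NP) holds in every smooth Euclidean domain. We prove Theorem 1.2 only for Euclidean domains.

(ii) Condition (NP) holds if $M\subset\mathbb R^d$ and $\Gamma$ is covered, up to a null set, by countably many hyperplanes. Indeed, a finite sequence of reflections in these hyperplanes composes to a map $x\mapsto Ox+c$. The direction of a corresponding closed trajectory lies in $\ker(O-I)$, and is parallel to $c\ne0$ if $O=I$. Trajectories meeting the exceptional null set can be ignored by Lemma 3.1.

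(iii) Several ideas are borrowed. Section 2 uses Rellich's identity, a Morawetz multiplier in the manner of Perthame and Vega [PV], and quasi-orthogonality as in Barnett and Hassell [BH]. Section 3 follows the scheme of Gérard and Leichtnam [GL] for relating interior and boundary semiclassical measures. Comparison with the tangent half-space at almost every boundary point appears in [Br]. Section 5 uses Seeley's observation that a ray need only be followed in one time direction.

(iv) Two points make these ideas work at Lipschitz regularity. The Morawetz estimate bounds the density of a family of waves pointwise, so the law of reflection is needed only almost everywhere. And Seeley's error terms are summable by the Cauchy–Crofton formula.

## 2. A priori estimates

The estimates of this section depend only on the Lipschitz character of $\Gamma$. They lead to Theorem 1.1(i).

Throughout, $h=\lambda^{-1}$ is small and constants are independent of $h$. Put
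$$H=\frac{h^2\Delta-1}{2h},\qquad D=h\nabla .$$
For a function $u$ on $M$, write $f=u|_\Gamma$, $g=h\partial_nu$ and $\mathcal E=|u|^2+|Du|^2$. The tangential part of $D$ is $D_\Gamma$.

We use the following regularity theorem [MT]. If $u\in H^1(M)$ and $\Delta u\in L^2(M)$, then $f\in H^1(\Gamma)$ if and only if $g\in L^2(\Gamma)$. In that case $u$ is the sum of an $H^2(X)$ function and a solution of $(\Delta+1)v=0$, where $\nabla v$ has nontangential limits almost everywhere and a nontangential maximal function in $L^2(\Gamma)$.

Let $\mathcal D$ be the space of such $u$. The theorem justifies the following integrations by parts, for $u,v\in\mathcal D$, a real Lipschitz function $m$ and a smooth real vector field $Y$:
$$2\langle Hu,v\rangle-2\langle u,Hv\rangle=\langle f,h\partial_nv\rangle_\Gamma-\langle g,v\rangle_\Gamma, \tag{2.1}$$
$$\int_Mm(|Du|^2-|u|^2)=2h\int_Mm\bar u\,Hu-h\int_M\bar u\,\nabla m\cdot Du+h\int_\Gamma mg\bar f, \tag{2.2}$$
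$$\begin{aligned}&\int_\Gamma\Bigl(Y\!\cdot n\,(|g|^2+|f|^2-|D_\Gamma f|^2)+2\operatorname{Re}\bigl(g\,\overline{Y\cdot D_\Gamma f}\bigr)\Bigr)\\&\quad=\int_M\Bigl(2\operatorname{Re}\nabla Y(Du,\overline{Du})-\operatorname{div}Y\,(|Du|^2-|u|^2)-4\operatorname{Re}\bigl(Hu\,\overline{Y\cdot Du}\bigr)\Bigr).\end{aligned} \tag{2.3}$$
Define
$$[u]^2=\|f\|^2+\|D_\Gamma f\|^2+\|g\|^2+\sup_{x\in X,\ r\ge h}\frac1r\int_{M\cap B(x,r)}\mathcal E .$$
Then $\int_M\mathcal E\le C[u]^2$. Summing over dyadic annuli also gives
$$\int_Mh^{-d}\bigl(1+\operatorname{dist}(\cdot,x)/h\bigr)^{-d-1}\mathcal E^{1/2}\le Ch^{(1-d)/2}[u]. \tag{2.4}$$

**Lemma 2.1.** *For $u\in\mathcal D$,*
$$[u]^2\le C\Bigl(\|u\|^2+\|f\|^2+\min(\|D_\Gamma f\|,\|g\|)^2+\int_M|Hu|\,\mathcal E^{1/2}\Bigr).$$

*Proof.* Let $I$ be the last integral and $\mathcal B=\|f\|^2+\|D_\Gamma f\|^2+\|g\|^2$. Taking $m=1$ in (2.2) gives $\int\mathcal E\le2\|u\|^2+2hI+h\mathcal B$. Taking $Y$ with $Y\cdot n\ge c>0$ in (2.3) gives
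$$\mathcal B\le C\Bigl(\|f\|^2+\min(\|D_\Gamma f\|,\|g\|)^2+\int\mathcal E+I\Bigr).$$
Hence $\mathcal B+\int\mathcal E$ satisfies the asserted bound.

Let $\chi\ge0$ be a cutoff supported below the injectivity radius of $X$ and equal to $1$ on $[0,r_0]$. Fix $x$ and $h\le r\le r_0$, and put
$$\varrho=\operatorname{dist}(\cdot,x),\quad w=(r^2+\varrho^2)^{1/2},\quad Y=\chi(\varrho)\nabla w,\quad m=\operatorname{div}Y-\chi r^2w^{-3}.$$
Since $\operatorname{Hess}(\varrho^2/2)\ge1-C\varrho^2$, we have $\nabla Y\ge\chi r^2w^{-3}-C$. Also $|Y|\le C$, $|m|\le C/w$ and $|\nabla m|\le C/w^2$. The first two terms of the integrand on the right of (2.3) are therefore together at least
$$\chi r^2w^{-3}\mathcal E-m(|Du|^2-|u|^2)-C\mathcal E.$$
Applying (2.2) to the middle term, we find
$$\frac1r\int_{M\cap B(x,r)}\mathcal E\le C\Bigl(\mathcal B+\int\mathcal E+I+h\int w^{-2}\mathcal E\Bigr).$$
For $r\ge r_0$ this is trivial.

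Let $\mathcal M$ be the supremum of the left side over $x$ and $r\ge N_0h$. For such $r$, a dyadic decomposition gives $h\int w^{-2}\mathcal E\le C\mathcal M/N_0$. This is absorbed when $N_0$ is a large constant. Balls with $h\le r\le N_0h$ are contained in balls of radius $N_0h$. ∎

Let $\lambda_j^2$ and $u_j$ be the Dirichlet eigenvalues and orthonormal eigenfunctions. The Dirichlet realization $H_D$ of $H$ has eigenvalues $s_j=(h^2\lambda_j^2-1)/2h$. On bounded ranges, $s_j=\lambda_j-\lambda+O(h)$. Put
$$\mathcal T=h\partial_n,\qquad\psi_j=\mathcal Tu_j,\qquad Z=(h^2\Delta_D+1)^{-1}.$$
Lemma 2.1 gives $[u]\le C(\|u\|+\|Hu\|)$ on the domain of $H_D$, and $[Zv]^2\le Ch^{-1}\|v\|^2$. Thus $\|\mathcal T(H_D-i)^{-1}\|\le C$ and $\|\mathcal TZ\|^2\le C/h$. Writing $\psi\otimes\psi=\langle\cdot,\psi\rangle\psi$, we get
$$\Bigl\|\sum_jc_j\,\psi_j\otimes\psi_j\Bigr\|\le C\quad\text{if}\quad|c_j|\le\frac1{1+s_j^2}+\frac h{(1+h^2\lambda_j^2)^2}. \tag{2.5}$$
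The Dirichlet heat kernel is dominated by that of $X$. Integrating its Gaussian bound gives
$$0\le Z^d(x,x')\le Ch^{-d}e^{-c\operatorname{dist}(x,x')/h}. \tag{2.6}$$

**Lemma 2.2.** *We have $\sum_{|s_j|\le1}|u_j(x)|^2\le Ch^{1-d}$ on $M$. Consequently $\#\{j:|\lambda_j-\lambda|\le1\}\le C\lambda^{d-1}$.*

*Proof.* A function $u$ in the span of these $u_j$ equals $Z^dv$, with $v$ in the same span and $[v]\le C\|u\|$. By (2.4) and (2.6), $|u(x)|\le Ch^{(1-d)/2}\|u\|$. Take the supremum over $u$, and then integrate in $x$. ∎

For $z\notin\operatorname{spec}H_D$ and $f\in H^1(\Gamma)$, let $u$ solve $(H-z)u=0$ with boundary value $f$, and put $\Lambda(z)f=g$. Thus $\Lambda(0)=R_{\rm scl}(\lambda)$. By (2.1), $u=-\frac12\sum_j(s_j-z)^{-1}\langle f,\psi_j\rangle u_j$ and
$$\Lambda(z)-\Lambda(z')=-\frac12\sum_j\Bigl(\frac1{s_j-z}-\frac1{s_j-z'}\Bigr)\psi_j\otimes\psi_j . \tag{2.7}$$
The operator $\Lambda_0=\Lambda(-1/h)$ belongs to the equation $(h^2\Delta+1)u=0$. It is self-adjoint, with quadratic form $h^{-1}\int\mathcal E\ge ch\|f\|_{H^{1/2}}^2$. Each $\Lambda(z)$ is a bounded perturbation of it, and $\Lambda(z)^*=\Lambda(\bar z)$. For fixed nonreal $z$, (2.5) gives $\|u\|\le C_z\|f\|$. So Lemma 2.1 gives
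$$\|\Lambda(z)f\|\le C_z(\|f\|+\|D_\Gamma f\|). \tag{2.8}$$

For $\operatorname{Im}z\ge0$, $\operatorname{Im}\zeta>0$ and $\phi\in L^2(\Gamma)$, consider the problem
$$(H-z)u=0,\qquad g-\zeta f=\phi. \tag{2.9}$$
By (2.2),
$$2\operatorname{Im}z\,\|u\|^2+\operatorname{Im}\zeta\,\|f\|^2=-\operatorname{Im}\langle\phi,f\rangle.$$
This identity, unique continuation and the Fredholm alternative show that (2.9) is uniquely solvable. Put $K(z,\zeta)\phi=f$. This operator is compact, has norm at most $1/\operatorname{Im}\zeta$, and is holomorphic in $z$ up to the real axis. It equals $(\Lambda(z)-\zeta)^{-1}$ when $\Lambda(z)$ is defined. By Lemma 2.1,
$$[u]\le C_{z,\zeta}\|\phi\|\qquad\text{if }\operatorname{Im}z>0. \tag{2.10}$$

The following is a Gårding inequality modulo a small subspace. Write $\mathsf m(\delta)=\#\{j:|s_j|\le\delta\}$.

**Proposition 2.3.** *Suppose $0\notin\operatorname{spec}H_D$, and let $0<\delta\le1$. There is a closed subspace $W_\delta\subset L^2(\Gamma)$, of codimension at most $\mathsf m(\delta)+C\delta^2h^{1-d}$, such that*
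$$ch\|f\|_{H^{1/2}}^2\le\langle\Lambda(0)f,f\rangle+C\delta^{-1}\|f\|^2,\qquad f\in W_\delta\cap H^1(\Gamma).$$

*Proof.* It suffices to write $\Lambda(0)-\Lambda_0$ as an operator of norm $O(1/\delta)$ plus one whose rank obeys the stated bound. By (2.5) and (2.7), $\Lambda(0)-\Lambda(i)$ has norm $O(1/\delta)$ once the terms with $|s_j|\le\delta$ are removed.

For $\Lambda(i)-\Lambda_0$, put $\theta_j=(2+2ih)/(1+h^2\lambda_j^2)$. Then
$$\frac1{s_j-i}-\frac1{s_j+1/h}=\frac{\theta_j^{d+1}}{s_j-i}+\frac{2h(\theta_j+\dots+\theta_j^d)}{1+h^2\lambda_j^2}.$$
The last term contributes a bounded operator, by (2.5). The other contributes a bounded multiple of
$$E=\mathcal T(H_D-i)^{-1}Z^d(\mathcal TZ)^* .$$
We claim that $\|E\|_{\rm HS}^2\le Ch^{1-d}$. At most $C\delta^2h^{1-d}$ singular values of $E$ then exceed $1/\delta$, which finishes the proof.

Fix $x$, and put $q=Z^d(\cdot,x)$ and $u=(H_D-i)^{-1}q$. Then $\|u\|^2\le\int|qu|$. By Lemma 2.1, (2.4) and (2.6),
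$$[u]^2\le C\int|q|\mathcal E^{1/2}\le Ch^{(1-d)/2}[u],$$
so $\|\mathcal Tu\|^2\le Ch^{1-d}$. Let $w=\operatorname{dist}(\cdot,\Gamma)/h$. Since $\int_M(1+w)^{-2}\le Ch$, integration in $x$ gives
$$\|\mathcal T(H_D-i)^{-1}Z^d(1+w)^{-1}\|_{\rm HS}^2\le Ch^{2-d}.$$

For $f\in H^1(\Gamma)$, the function $v=(\mathcal TZ)^*f$ is an $H^1$ solution of $(h^2\Delta+1)v=0$. Testing against $w^2v$ gives
$$\|D(wv)\|^2+\|wv\|^2=\|vDw\|^2\le\|v\|^2.$$
Hence $\|(1+w)(\mathcal TZ)^*\|^2\le C/h$, and the claim follows. ∎

**Remark 2.4.** The eigenvalues $a$ of $R_{\rm scl}(\lambda)$ correspond, with multiplicity, to the nonzero eigenvalues $(a-i)^{-1}$ of $K(0,i)$. This compact operator is norm continuous in $\lambda$. It is normal off a discrete set of $\lambda$, hence for all $\lambda$. So for finite $a_1,a_2$, small $\varepsilon>0$ and $\lambda'$ close enough to $\lambda$,
$$\mathsf N(\lambda';a_1+\varepsilon,a_2-\varepsilon)\le\mathsf N(\lambda;a_1,a_2)\le\mathsf N(\lambda';a_1-\varepsilon,a_2+\varepsilon).$$
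Also $\mathsf N(\lambda;-\infty,a_2)=\sup_{a_1}\mathsf N(\lambda;a_1,a_2)$, and $\kappa$ is continuous. It therefore suffices to prove Theorem 1.1 when $\lambda^2$ is not a Dirichlet eigenvalue.

*Proof of Theorem 1.1(i).* Take $\delta=1$. On the intersection of $W_1$ with the spectral subspace of $\Lambda(0)$ for $(-\infty,a)$, we have $\|f\|^2_{H^{1/2}}\le C(1+a_+)\lambda\|f\|^2$. Such a space has dimension at most $C((1+a_+)\lambda)^{d-1}$, as one sees from Fourier series in graph coordinates. By Lemma 2.2, $W_1$ has codimension $O(\lambda^{d-1})$. ∎

## 3. Reflection at a Lipschitz boundary

Here we show that suitable families of about $h^{1-d}$ waves are transported along billiard trajectories.

### The billiard map

Let $\Phi_t$ be the geodesic flow of $X$, with generator $V$, and let $dq$ be Liouville measure on $S^*X$. Points of $T^*\Gamma$, over points of differentiability of $\Gamma$, are written $p=(y,\xi')$. Put $dp=d\sigma(y)\,d\xi'$, where $\sigma$ is surface measure.

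On $B^*\Gamma=\{|\xi'|<1\}$ put $\eta=(1-|\xi'|^2)^{1/2}$. Let $p_+$ and $p_-$ be the unit covectors over $p$ pointing into and out of $M$. Following the geodesic backwards from $p_-$, let $\ell(p)\in(0,\infty]$ be the time at which it first meets $\Gamma$. If it does so at a covector $p'_+$, put $\mathcal Sp=p'$. Let $t_n(p)=\sum_{i<n}\ell(\mathcal S^ip)$.

**Lemma 3.1.** *(i) Almost every geodesic meets $\Gamma$ at a discrete set of times, and only at covectors $p_\pm$ with $p$ outside any prescribed null set. For either sign and Borel $F\ge0$,*
$$\int_{S^*X}\ \sum_{(t,p):\,\Phi_t(p_\pm)=q}F(t,p)\,dq=\int_{\mathbb R}\int_{B^*\Gamma}F(t,p)\,dp\,dt. \tag{3.1}$$

*(ii) The map $\mathcal S$ is defined almost everywhere on $\{\ell<\infty\}$, is injective, and preserves $dp$. For almost every $p$ with an infinite orbit, $t_n(p)\to\infty$ and $\limsup_n\eta(\mathcal S^np)>0$. Under (NP), almost no $p$ is periodic.*

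*Proof.* The map $(t,q)\mapsto\Phi_t(q)$ from $\mathbb R\times S^*_\Gamma X$ to $S^*X$ is locally Lipschitz. Its Jacobian is the absolute value of the normal component of $q$. So (i) follows from the area formula. By (3.1), a property of almost every geodesic holds for the geodesics through $p_\pm$ for almost every $p$. In particular $\mathcal S$ is defined almost everywhere on $\{\ell<\infty\}$, and it is clearly injective.

Let $E$ be a Borel subset of its domain. The function $1_E(p)1_{[0,1]}(t+\ell(p))$, with the sign $-$, and the function $1_{\mathcal SE}(p)1_{[0,1]}(t)$, with the sign $+$, give the same left side in (3.1). Hence $|\mathcal SE|=|E|$.

If $\theta>0$ is measurable, Fatou's lemma now gives $|\{\theta\circ\mathcal S^n\to0\}|\le|\{\theta<\varepsilon\}|$ for every $\varepsilon>0$. So the set on the left is null. Apply this to $\ell$ and to $\eta$.

For the last assertion, use (3.1) with the sign $-$ and $F=1_E(p)1_{(-\ell(p),0)}(t)$, where $E$ is the periodic set. ∎

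### Weak symbols

Up to a null set, $\Gamma$ is a finite disjoint union of open pieces of graph charts. Any given chart over a small ball may be taken as one of the pieces. Placing their coordinate images disjointly in $\mathbb R^{d-1}$, we identify $\Gamma$ with a bounded open set $G$. Then $d\sigma=J\,dy$ with $J^{\pm1}$ bounded, and $dp$ becomes Lebesgue measure on $T^*G$.

For $b\in L^2(T^*\Gamma)$ put
$$\operatorname{Op}(b)f(y)=(2\pi h)^{1-d}\iint e^{i(y-y')\cdot\xi/h}\,b(y,\xi)f(y')\,dy'\,d\xi,$$
with $f$ extended by zero. Call $b$ *smooth* if $b\in C_c^\infty(T^*G)$.

Let $\tau=(2\pi h)^{d-1}\operatorname{tr}$ and $\|A\|_\tau^2=\tau(A^*A)$. Call $A$ *negligible* if $\|A\|_\tau\to0$. Plancherel's theorem gives $\|\operatorname{Op}(b)\|_\tau\le C\|b\|_{L^2}$. For smooth symbols, the usual calculus shows that $\limsup\|\operatorname{Op}(b)\|\le C\sup|b|$ and that $\operatorname{Op}(b)\operatorname{Op}(b')-\operatorname{Op}(bb')$ is negligible.

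Moreover, $\operatorname{Op}(b)^*-\operatorname{Op}(\bar b)$ is negligible for every $b\in L^2$. For the adjoint $\dagger$ with respect to $dy$, this follows from the smooth case by density. It then holds for $*$ because $\operatorname{Op}(b)^*=J^{-1}\operatorname{Op}(Jb)^\dagger$.

**Lemma 3.2.** *Let $K=K_h$ be uniformly bounded on $L^2(\Gamma)$. Every sequence $h\to0$ has a subsequence along which*
$$\tau\bigl(\operatorname{Op}(b)K\operatorname{Op}(b')\bigr)\to\int bb'k\,dp\qquad(b,b'\in L^2)$$
*for some $k\in L^\infty(T^*\Gamma)$, called the weak symbol of $K$. It has the following properties.*

*(i) We have $\|k\|_\infty\le C\limsup\|K\|$ and $\|k\|_2\le C\limsup\|K\|_\tau$. If $\|K\|_\tau$ is bounded, then $\tau(\operatorname{Op}(b)K)\to\int bk$ for $b\in L^2$.*

*(ii) The identity has weak symbol $1$, and $K^*$ has weak symbol $\bar k$. If $K\ge0$ then $k\ge0$. Multiplying $K$ on either side by a bounded function $\chi(y)$, or by $\operatorname{Op}(c)$ with $c$ smooth, multiplies $k$ by $\chi$ or by $c$.*

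*Proof.* By separability, the left side converges along a subsequence to a bounded bilinear form $\mathcal B(b,b')$ on $L^2$. Cyclicity of the trace gives $\mathcal B(cb,b')=\mathcal B(b,cb')$ for smooth symbols. The operator representing $\mathcal B$ therefore commutes with multiplications, so it is a multiplication.

For the statements involving $\|K\|_\tau$, take $b,b'$ smooth with $0\le b'\le1$ and $b'=1$ on $\operatorname{supp}b$. Then use the Cauchy–Schwarz inequality and density. The remaining statements follow from the rules above and the identity $\chi\operatorname{Op}(b')=\operatorname{Op}(\chi b')$. ∎

### The transport equation

Fix $\epsilon\ge0$. Suppose that, for each $h$ in a sequence tending to $0$, we have countably many $v_j\in\mathcal D$ with $Hv_j=z_jv_j$ and $\operatorname{Im}z_j=\epsilon$. Call the family *admissible* if
$$\sum_j[v_j]^2\le Ch^{1-d},\qquad[v]+\|Hv\|\le C\|c\|_{\ell^2}\ \text{ for all finite sums }v=\sum c_jv_j. \tag{3.2}$$
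Functions on $M$ are extended by zero to $X$. Let $\mathsf v,\mathsf f,\mathsf g$ be the operators sending $c\in\ell^2$ to $v$ and to its two boundary data.

After passing to a subsequence we obtain two limits. The first is a finite semiclassical measure $\mu\ge0$ on $T^*X$. It satisfies $\tau(A\mathsf v\mathsf v^*)\to\int\mathsf a\,d\mu$ for semiclassical pseudodifferential operators $A$ with symbol $\mathsf a\in C_c^\infty(T^*X)$.

The second is the bounded nonnegative $2\times2$ matrix $\rho(p)$ formed by the weak symbols of $\mathsf{ff}^*,\mathsf{fg}^*,\mathsf{gf}^*,\mathsf{gg}^*$. We regard linear forms $l,l'$ in $(f,g)\in\mathbb C^2$ as row vectors, and write $\rho(l,l')=l\rho\,l'^*$ and $\rho(l)=\rho(l,l)$.

Define
$$\beta(p)=\begin{cases}-i\eta,&|\xi'|<1,\\(|\xi'|^2-1)^{1/2},&|\xi'|>1.\end{cases}$$
On $B^*\Gamma$ put $\alpha_\pm=\frac12(f\pm ig/\eta)$ and $j_\pm=\eta\,\rho(\alpha_\pm)$. These are the fluxes leaving and reaching the boundary. They satisfy
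$$0\le j_\pm\le C\|\rho\|_\infty/\eta,\qquad j_+-j_-=-\operatorname{Im}\rho(g,f),\qquad\rho(g-\beta f)=4\eta j_-. \tag{3.3}$$
In particular they are integrable.

**Proposition 3.3.** *For an admissible family the following hold.*

*(i) We have $\rho(g-\beta f)=0$ almost everywhere in $\{|\xi'|>1\}$.*

*(ii) The measure $\mu$ is carried by $S^*M$, and for $\mathsf a\in C^\infty(S^*X)$,*
$$\int(2\epsilon\mathsf a-V\mathsf a)\,d\mu=\int_{B^*\Gamma}\bigl(\mathsf a(p_+)j_+-\mathsf a(p_-)j_-\bigr)\,dp. \tag{3.4}$$

*(iii) If $\epsilon>0$, then $j_-(p)=e^{-2\epsilon\ell(p)}j_+(\mathcal Sp)$ almost everywhere. The right side is read as $0$ when $\ell(p)=\infty$.*

*Proof.* Let $A=A^*$ have real symbol $\mathsf a\in C_c^\infty(T^*X)$. By (2.4), $|Av(x)|+|DAv(x)|\le Ch^{(1-d)/2}[v]$. Taking the supremum over $c$ in (3.2) gives
$$\sum_j\bigl(|Av_j(x)|^2+|DAv_j(x)|^2\bigr)\le Ch^{1-d}\qquad\text{for all }x\in X. \tag{3.5}$$
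Thus $|\mathsf a|^2\mu$ projects to a measure with bounded density on $X$, and $\mu$ has no mass over $\Gamma$. Over $M$, the equation confines $\mu$ to $|\xi|=1$.

*Step 1: rescaling.* Fix $y\in G$ at which the graph function is differentiable and its gradient has a Lebesgue point. Take any sequence $v=\sum c_jv_j$ with $\|c\|\le1$. In local coordinates put $U_h(x)=h^{(d-1)/2}v(y+hx)$.

By (3.2), the squared $H^1$ norm of $U_h$ on the part of the rescaled domain in $|x|<r$ is at most $Cr$, for $r\ge1$. Its boundary data are bounded in $L^2$. It solves the rescaled Helmholtz equation with an error $O(h^{1/2})$ in $L^2$.

Flatten the rescaled boundary onto its tangent plane by a vertical shift. These maps are uniformly bi-Lipschitz and tend to the identity, and their derivatives converge locally in measure. We may therefore pass to the limit in the weak formulation. Along a subsequence, $U_h$ converges weakly in $H^1_{\rm loc}$, up to the boundary, to a solution $U$ of $\Delta U=U$ in the tangent half-space. The limit has the same growth bound. Its boundary data $f_0,g_0\in L^2(T_y\Gamma)$ are the weak limits of the rescaled data.

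Let $s$ be the distance to the boundary of the half-space, and take the tangential Fourier transform. Solving the resulting ordinary differential equation gives
$$\hat U(\xi',s)=\cos(s\eta)\hat f_0-\eta^{-1}\sin(s\eta)\hat g_0.$$
The coefficients are entire in $\eta^2=1-|\xi'|^2$, so there is no singular part on $|\xi'|=1$.

For $|\xi'|>1$ we have $\hat U+\beta^{-1}\partial_s\hat U=e^{\beta s}(\hat f_0-\hat g_0/\beta)$. Test this against $e^{-\beta s}\theta(\xi')$ with $\theta\in C_c^\infty(\{|\xi'|>1\})$, average over $s\in[r,r+1]$, and let $r\to\infty$. The growth bound forces $\hat g_0=\beta\hat f_0$ in this region.

*Step 2: boundary values of $Av$.* For $p\in T^*\Gamma$ and $(f,g)\in\mathbb C^2$, let $U_p(s)=0$ for $s<0$. For $s>0$ let
$$U_p(s)=\alpha_+e^{i\eta s}+\alpha_-e^{-i\eta s}\quad(|\xi'|<1),\qquad U_p(s)=e^{-\beta s}f\quad(|\xi'|>1).$$
Put $w=\mathsf a(y,\xi',-i\partial_s)U_p$, where the last argument of $\mathsf a$ is the inward normal component. Define linear forms in $(f,g)$ by $b_0=w(0)$ and $b_1=-w'(0)$. Their coefficients are measurable and have bounded support. They are bounded, because $|U_p(s)|\le|f|+s|g|$.

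Let $b$ be the indicator function of a bounded subset of $\{|\xi'|>1\}$. We claim that the operators from $\ell^2$ to $L^2(\Gamma)$ given by
$$(A\mathsf v)|_\Gamma-\operatorname{Op}(b_0)(\mathsf f,\mathsf g),\qquad h\partial_nA\mathsf v-\operatorname{Op}(b_1)(\mathsf f,\mathsf g),\qquad\operatorname{Op}(b)\mathsf g-\operatorname{Op}(b\beta)\mathsf f$$
are negligible. If $\mathcal L$ is any one of them, then
$$\|\mathcal L\|_\tau^2=\int_\Gamma(2\pi h)^{d-1}\sup_{\|c\|\le1}|(\mathcal Lc)(y)|^2\,d\sigma(y).$$
The integrand is uniformly bounded, by (3.5) and Plancherel's theorem.

It also tends to zero at every $y$ as in Step 1. To see this, choose $c$ nearly attaining the supremum and pass to a limit $U$. The rescaled kernel of $A$ converges, with uniform rapid decay, to that of the Fourier multiplier $\mathsf a(y,-i\nabla)$. Hence $h^{(d-1)/2}Av(y)$ tends to $(\mathsf a(y,-i\nabla)U)(0)$. By Step 1, this value equals $b_0(y,-i\nabla')(f_0,g_0)$ evaluated at $0$. By weak $L^2$ convergence of the data, that is also the limit of $h^{(d-1)/2}\operatorname{Op}(b_0)(f,g)(y)$. The other two operators are treated in the same way.

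Dominated convergence proves the claim. Negligibility of the third operator gives (i).

*Step 3: the flux.* Apply (2.1) to $v_j$ and $Av_j$, take imaginary parts, and sum over $j$. On $S^*X$ the principal symbol of $i[H,A]$ is $V\mathsf a$. By Step 2 and Lemma 3.2(i),
$$\int(2\epsilon\mathsf a-V\mathsf a)\,d\mu=\int_{T^*\Gamma}\operatorname{Im}\bigl(\rho(f,b_1)-\rho(g,b_0)\bigr)\,dp.$$
For a single vector $(f,g)$, let $\widetilde U_p$ be the Fourier transform of $U_p$ in $s$. Then
$$\operatorname{Im}(f\bar b_1-g\bar b_0)=\frac1{2\pi}\operatorname{Im}\int\mathsf a(y,\xi',t)(itf-g)\overline{\widetilde U_p(t)}\,dt. \tag{3.6}$$
If $|\xi'|>1$ and $g=\beta f$, then $\widetilde U_p=f/(\beta+it)$, and (3.6) vanishes. If $|\xi'|<1$, then
$$\widetilde U_p=\mathrm{p.v.}\frac{g-itf}{t^2-\eta^2}+\pi\alpha_+\delta_\eta+\pi\alpha_-\delta_{-\eta},$$
and $itf-g=\pm2i\eta\alpha_\pm$ at $t=\pm\eta$. So (3.6) equals $\eta\bigl(\mathsf a(p_+)|\alpha_+|^2-\mathsf a(p_-)|\alpha_-|^2\bigr)$. Writing $\rho(p)$ as a sum of nonnegative rank-one matrices and using (i), we obtain (3.4).

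*Step 4: integration along geodesics.* Let $\epsilon>0$. Insert $\mathsf a=\int_0^Le^{-2\epsilon t}c\circ\Phi_t\,dt$ in (3.4), with $c\in C^\infty(S^*X)$, and let $L\to\infty$. By (3.1), $\mu$ has the density
$$q\mapsto\sum_\pm\ \pm\!\!\sum_{t>0,\ \Phi_t(p_\pm)=q}\!\!e^{-2\epsilon t}j_\pm(p),$$
and the sum converges absolutely almost everywhere.

Along almost every geodesic, this density decays like $e^{-2\epsilon t}$ between crossings of $\Gamma$. It jumps by $j_+$ on entering $M$ and by $-j_-$ on leaving. It vanishes outside $M$ by (ii), and it vanishes if there has been no earlier crossing. This proves (iii). ∎

## 4. Semiclassical spectral asymptotics

We now complete the proof of Theorem 1.1. We compute the weak symbol of the resolvent at complex frequency, and then return to the real axis.

**Proposition 4.1.** *Fix $z,\zeta$ with $\epsilon=\operatorname{Im}z>0$ and $\operatorname{Im}\zeta>0$. Let $k$ be a weak symbol of $K(z,\zeta)$. Then $k=(\beta-\zeta)^{-1}$ almost everywhere in $\{|\xi'|>1\}$. Almost everywhere in $B^*\Gamma$,*
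$$|1-(\beta-\zeta)k|^2\le C_\zeta\,e^{-2\epsilon\ell(p)}/\eta(\mathcal Sp), \tag{4.1}$$
*where $C_\zeta$ is independent of $z$ and the right side is $0$ if $\ell(p)=\infty$. Under (NP), $k=(\beta-\zeta)^{-1}$ almost everywhere.*

*Proof.* Let $0\le b\le1$ be smooth, and let $(e_j)$ be an orthonormal basis of $L^2(\Gamma)$. By (2.10), the solutions of (2.9) with data $\operatorname{Op}(b)e_j$ form an admissible family. For this family, $\mathsf f=K\operatorname{Op}(b)$ and $\mathsf g-\zeta\mathsf f=\operatorname{Op}(b)$. Writing $\phi=g-\zeta f$, Lemma 3.2 gives
$$\rho(\phi)=b^2,\qquad\rho(f,\phi)=kb^2,\qquad\|\rho\|_\infty\le C_\zeta,$$
with $C_\zeta$ independent of $b$ and $z$. Where $b=1$, the Cauchy–Schwarz inequality gives
$$|1-(\beta-\zeta)k|^2=|\rho(g-\beta f,\phi)|^2\le\rho(g-\beta f).$$
For $|\xi'|>1$ the right side vanishes, by Proposition 3.3(i). In $B^*\Gamma$ it is at most $4j_-$.

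Where $b=0$, (3.3) gives $j_+-j_-=-\operatorname{Im}\zeta\,\rho(f)\le0$. Iterating Proposition 3.3(iii), we conclude that
$$|1-(\beta-\zeta)k(p)|^2\le C_\zeta\,e^{-2\epsilon t_n(p)}/\eta(\mathcal S^np) \tag{4.2}$$
for almost every $p$ with $b(p)=1$ and $b(\mathcal S^ip)=0$ for $0<i<n$. The right side is $0$ if $t_n(p)=\infty$.

Let $b$ run through a countable family that separates each point of $T^*G$, in this sense, from each finite set not containing it. Taking $n=1$ gives (4.1). For almost every nonperiodic $p$ we obtain (4.2) for all $n$ along its orbit. By Lemma 3.1(ii), the infimum of the right sides is zero. ∎

**Proposition 4.2.** *Assume (NP), and let $I$ be a bounded interval. Then $\sum_{s_j\in I}\psi_j\otimes\psi_j$ has weak symbol $\frac2\pi|I|\eta$, where $\eta$ is extended by zero outside $B^*\Gamma$.*

*Proof.* Fix $z$ with $\operatorname{Im}z>0$ and a smooth $b$. For $t>0$, put $\Lambda=\Lambda(z)$ and $K=K(z,it)$. On $H^1(\Gamma)$ we have
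$$\Lambda=-it(1+itK)+\Lambda K\Lambda.$$
By (2.8), $\|\Lambda\operatorname{Op}(b)\|_\tau$ and $\|\Lambda^*\operatorname{Op}(b)\|_\tau$ are bounded. So the last term contributes $O(1/t)$ to $\tau(\operatorname{Op}(b)^*\Lambda\operatorname{Op}(b))$. The other term has weak symbol $-it\beta/(\beta-it)$, which tends to $\beta$ as $t\to\infty$. Hence
$$\tau(\operatorname{Op}(b)^*\Lambda\operatorname{Op}(b))\to\int\beta|b|^2\,dp.$$
Taking imaginary parts and using (2.7), we get
$$(2\pi h)^{d-1}\sum_j\frac{\operatorname{Im}z}{|s_j-z|^2}\|\operatorname{Op}(b)^*\psi_j\|^2\to2\int\eta|b|^2\,dp$$
for every $z$ in the upper half-plane. By uniqueness of the Herglotz representation, the measures $(2\pi h)^{d-1}\sum_j\|\operatorname{Op}(b)^*\psi_j\|^2\delta_{s_j}$ converge vaguely to $\frac2\pi\bigl(\int\eta|b|^2\bigr)ds$. Evaluating on $I$ proves the proposition. ∎

**Proposition 4.3.** *Under (NP), $\lim_{\delta\to0}\limsup_{h\to0}h^{d-1}\mathsf m(\delta)=0$.*

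*Proof.* It suffices to show that $h^{d-1}\mathsf m(\delta_h)\to0$ whenever $\delta_h\to0$. By Lemmas 2.1 and 2.2, the family $\{u_j:|s_j|\le\delta_h\}$ is admissible with $\epsilon=0$. The zero extensions satisfy $\|Du_j\|_{L^2(X)}\le C$, so no mass escapes to infinite frequency. Thus the total mass of $\mu$ is $\lim(2\pi h)^{d-1}\mathsf m(\delta_h)$, and we must show that $\mu=0$.

Proposition 4.2 gives $\rho=0$. By (3.4), $\mu$ is invariant under the geodesic flow of $X$.

We use the microlocal trace formula on the closed manifold $X$ [DG, DS]. Let $w$ be a Schwartz function with $\operatorname{supp}\hat w\subset(-1,1)$. If no point of $S^*X\cap\operatorname{supp}\mathsf a$ has a period in $(0,T]$, then
$$\tau\bigl(A^*w(TH_X)A\bigr)\to\frac1{2\pi T}\int w\,ds\int_{S^*X}|\mathsf a|^2\,dq,$$
where $H_X$ is $H$ acting on $X$.

Choose $w\ge0$ with $w(0)>1$, so that $1\le w(s)+Cs^2$. Take $A$ with kernel compactly supported in $M\times M$. Then $H_XAu_j=[H,A]u_j+s_jAu_j$. Since the $u_j$ are orthonormal, we obtain
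$$\int|\mathsf a|^2\,d\mu\le\frac CT\int|\mathsf a|^2\,dq+CT^2\int|V\mathsf a|^2\,d\mu, \tag{4.3}$$
with $C$ depending only on $w$.

Suppose that $t\mapsto\Phi_t(q_0)$ is injective on $[-L,L]$ and stays in $S^*M$. Choose a flow box around this segment. In it, both $\mu$ and $dq$ are products of $dt$ with transversal measures. Take $\mathsf a=\chi(t/L)b$, where $\chi\in C_c^\infty(-1,1)$ is fixed and $b$ is any transversal test function. Take $T=cL$ with $c$ small. The last term of (4.3) is then absorbed, and we get $\mu\le CL^{-1}dq$ near $q_0$, with $C$ independent of $q_0$ and $L$.

Small $L$ is available at every point of $S^*M$, so $\mu$ is absolutely continuous. It is invariant and carried by $S^*M$, while almost every geodesic that meets $\Gamma$ crosses it. So $\mu$-almost every geodesic stays in $M$, and by (NP) it is not closed. On such a geodesic every $L$ is available. Hence $\mu=0$. ∎

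For $|\xi'|<1$ let $\nu_p$ be the Cauchy distribution $\pi^{-1}\eta(a^2+\eta^2)^{-1}da$. For $|\xi'|>1$ let it be the unit mass at $\beta(p)$. In both cases
$$\int\frac{d\nu_p(a)}{a-\zeta}=\frac1{\beta(p)-\zeta},\qquad\operatorname{Im}\zeta>0.$$
For fixed $y$, an integration by parts in $\eta$ gives
$$\begin{aligned}\int\nu_p((-\infty,a))\,d\xi'&=\int_{|\xi'|<1}\Bigl(\frac12+\frac1\pi\arctan\frac a\eta\Bigr)d\xi'+\omega_{d-1}\bigl((1+a_+^2)^{\frac{d-1}2}-1\bigr)\\&=(2\pi)^{d-1}\bigl(\kappa(a)-\kappa(-\infty)\bigr).\end{aligned} \tag{4.4}$$

*Proof of Theorem 1.1(ii). Step 1: real frequency.* We have
$$K(0,\zeta)-K(i\epsilon,\zeta)=K(0,\zeta)\bigl(\Lambda(i\epsilon)-\Lambda(0)\bigr)K(i\epsilon,\zeta).$$
Take $\epsilon=\delta^3$. By (2.5) and (2.7), the terms with $|s_j|>\delta$ contribute an operator of norm $O(\delta)$. The rest has rank at most $\mathsf m(\delta)$, and is uniformly bounded because the left side is.

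Letting $\delta\to0$, Lemma 3.2(i) and Propositions 4.1 and 4.3 show that every weak symbol of $K(0,\zeta)$ equals $(\beta-\zeta)^{-1}$. The functions $(a-\zeta)^{-1}$ and their conjugates span a dense subspace of $C_0(\mathbb R)$. So for $\varphi\in C_c(\mathbb R)$, the operator $\varphi(\Lambda(0))$ has weak symbol $\int\varphi\,d\nu_p$. This holds for every choice of the pieces forming $G$.

*Step 2: traces.* Choose Lipschitz functions $\chi_i$, compactly supported in graph charts, with $\sum\chi_i^2=1$. In each chart choose a smooth cutoff $\chi_i'$ equal to $1$ on $\operatorname{supp}\chi_i$. For large $\Xi$, put
$$b_i=\chi_i'(y)1_{|\xi|\le\Xi},\qquad\Pi=\sum_i\chi_i\operatorname{Op}(b_i)^2\chi_i,$$
quantizing each $b_i$ in its own chart. Then $\|\Pi\|\le C$ and $\|(1-\Pi)f\|^2\le C\Xi^{-1}h\|f\|^2_{H^{1/2}}$.

The function $\int\varphi\,d\nu_p$ has bounded support in $T^*\Gamma$. So for large $\Xi$, Step 1 gives
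$$\tau\bigl(\varphi(\Lambda(0))\Pi\bigr)\to\iint\varphi\,d\nu_p\,dp.$$
The range of $\varphi(\Lambda(0))$ has dimension $O(h^{1-d})$, by part (i). Split it into its intersection with $W_\delta$ and the orthogonal complement of that intersection. Proposition 2.3 gives
$$\bigl|\tau\bigl(\varphi(\Lambda(0))(1-\Pi)\bigr)\bigr|\le C_\varphi\bigl((\delta\Xi)^{-1/2}+h^{d-1}\mathsf m(\delta)+\delta^2\bigr). \tag{4.5}$$
Let $h\to0$, then $\Xi\to\infty$, then $\delta\to0$. By (4.4),
$$h^{d-1}\operatorname{tr}\varphi(\Lambda(0))\to\operatorname{vol}'(\Gamma)\int\varphi\,d\kappa.$$
Since $\kappa$ is continuous, (1.2) follows for finite $a_1$.

Finally, Proposition 2.3 gives
$$\mathsf N(\lambda;-\infty,-C/\delta)\le\mathsf m(\delta)+C\delta^2h^{1-d}. \tag{4.6}$$
With Proposition 4.3, this extends (1.2) to $a_1=-\infty$. ∎

*Proof of Theorem 1.1(iii).* Fix $L\ge1$. For $0\le s\le L$ we have $\Lambda(s)=(\lambda_s/\lambda)R_{\rm scl}(\lambda_s)$, where $\lambda_s=\lambda(1+2hs)^{1/2}$. Both $\lambda_s/\lambda$ and $d\lambda_s/ds$ tend to $1$ uniformly. It therefore suffices to repeat the preceding proof for $L^{-1}\int_0^L\varphi(\Lambda(s))\,ds$, letting $h\to0$ and then $L\to\infty$.

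In Step 1, Cauchy's theorem and the bound $\|K\|\le1/\operatorname{Im}\zeta$ give
$$\frac1L\int_0^LK(s,\zeta)\,ds=\frac1L\int_0^LK(s+i\sqrt L,\zeta)\,ds+O(L^{-1/2})$$
in norm. Apply (4.1) for each $s$, and Fatou's lemma to the integral in $s$. Every weak symbol of the left side then differs from $(\beta-\zeta)^{-1}$ by at most
$$C_\zeta L^{-1/2}+C_\zeta1_{B^*\Gamma}\min\bigl(1,\ e^{-\sqrt L\,\ell(p)}\eta(\mathcal Sp)^{-1/2}\bigr).$$
This tends to zero boundedly almost everywhere as $L\to\infty$.

In Step 2, apply (4.5) and (4.6) at frequency $\lambda_s$. The number $\mathsf m(\delta)$ is then at most $\#\{j:|\lambda_j-\lambda_s|\le2\delta\}$. By Lemma 2.2, its mean over $[0,L]$ is at most $C\delta h^{1-d}$ for small $h$, with $C$ independent of $L$. This replaces Proposition 4.3. ∎

## 5. Relation to the Dirichlet counting function

In this section $M\subset\mathbb R^d$, and we prove Theorem 1.2.

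Suppose $\lambda^2$ is not a Dirichlet eigenvalue. Then $H^1(M)$ is the direct sum of $H^1_0(M)$ and the solutions of $\Delta u=\lambda^2u$. The summands are orthogonal for the form
$$\lambda^{-1}\|\nabla u\|^2-\lambda\|u\|^2-a\|f\|^2,$$
and on the second summand this is the form of $\Lambda(0)-a$. So, as in [Fr, HI],
$$\mathsf N_a(\lambda)=\mathsf N_{-\infty}(\lambda)+\mathsf N(\lambda;-\infty,a).$$
The form decreases with $\lambda$. Hence $\mathsf N_a$ is monotone, and the excluded values of $\lambda$ do not affect its asymptotics. By Theorem 1.1, it remains to treat the Dirichlet condition. Thus we must estimate the integral of
$$\mathcal R_\lambda(x)=\sum_{\lambda_j<\lambda}|u_j(x)|^2-c_d\lambda^d.$$

Let $\gamma=\operatorname{dist}(\cdot,\Gamma)$, and fix a small $c_0>0$. Choose Whitney balls $B_i=B(x_i,w_i)$ with $w_i=c_0\gamma(x_i)$, such that the concentric balls of radius $w_i/2$ cover $M$ and those of radius $w_i/10$ are disjoint. Choose real $\theta_i\in C_c^\infty(B_i)$ with $\sum\theta_i^2=1$ on $M$ and $|\partial^\alpha\theta_i|\le C_\alpha w_i^{-|\alpha|}$. The number of $i$ with $t\le w_i\le2t$ is $O(t^{1-d})$.

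For a unit vector $\omega$, let $t_\pm$ be the first positive times at which $\gamma(x_i\pm t\omega)=3w_i$. Put $T_i(\omega)=\max(t_+,t_-)$.

**Lemma 5.1.** *If $c_0$ is small enough, then $\sum_iw_i^d\int_{S^{d-1}}T_i(\omega)^{-1}d\omega<\infty$.*

*Proof.* Let $\ell(x,\omega)$ be the length of the component of $M\cap(x+\mathbb R\omega)$ containing $x$. Formula (3.1), with $F=1_{(-\ell(p),0)}(t)/\ell(p)$, is the Cauchy–Crofton formula
$$\int_M\int_{S^{d-1}}\frac{d\omega\,dx}{\ell(x,\omega)}=\omega_{d-1}\operatorname{vol}'(\Gamma). \tag{5.1}$$

Since $\sum w_i^d<\infty$, we need only consider pairs $(i,\omega)$ with $T_i(\omega)<r_0$, for a small fixed $r_0$. All points used below then lie in one coordinate cylinder, chosen in terms of $i$ alone. In this cylinder $M=\{F>0\}$, where $F(x)=x_d-\varphi(x')$. Let $L_0\ge1$ bound the Lipschitz constants of these functions $F$, and take $c_0\le1/(12L_0)$.

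Translate $B_i$ towards the boundary, putting $B_i'=B_i-5L_0w_ie_d$. Then $B_i'\subset B(x_i,\gamma(x_i)/2)$. So these balls lie in $M$ and have bounded overlap.

We have $F(x_i\pm t_\pm\omega)\le3L_0w_i$. Hence $F(x\pm t_\pm\omega)<0$ for all $x\in B_i'$, and so $\ell(x,\omega)\le2T_i(\omega)$ there. Thus
$$\frac{w_i^d}{T_i(\omega)}\le C\int_{B_i'}\frac{dx}{\ell(x,\omega)}.$$
Sum over $i$, integrate in $\omega$, and use (5.1). ∎

**Lemma 5.2.** *If $w_i\ge h$, then*
$$\Bigl|\int\theta_i^2\mathcal R_\lambda\Bigr|\le C\lambda^{d-1}\Bigl(w_i^d\int_{S^{d-1}}\frac{d\omega}{T_i(\omega)}+w_i^{d-1}\Bigl(\frac h{w_i}\Bigr)^{1/2}\Bigr).$$

*Proof.* By scaling and translation, we may assume that $w_i=1$, $x_i=0$ and $h\le1$. The constants below depend only on $d$ and the bounds on the derivatives of $\theta=\theta_i$.

Let $\phi_\xi=\theta e^{ix\cdot\xi/h}$. Let $m_\xi$ and $m_\xi^0$ be its spectral measures for $H_D$ and for $H$ on $\mathbb R^d$. They have the same mass, and Plancherel's theorem gives
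$$\int\theta^2\mathcal R_\lambda=(2\pi h)^{-d}\int(m_\xi-m_\xi^0)\bigl((-\infty,0)\bigr)\,d\xi. \tag{5.2}$$
For every $N$ we have $\|(h^2\Delta-|\xi|^2)^N\phi_\xi\|\le C_Nh^N(1+|\xi|)^N$. By Chebyshev's inequality, the region $\bigl||\xi|-1\bigr|\ge\frac12$ contributes $O(h^\infty)$ to (5.2).

For the remaining $\xi$, put $\omega=\xi/|\xi|$ and $T=\frac12\min(T_i(\omega),h^{-1/2})$. Suppose that $T_i(\omega)=t_+$; otherwise reverse time. Then $B(t\xi,3)\subset M$ for $0\le t\le T$.

The free solution $e^{-itH}\phi_\xi$ is a plane wave times $(e^{-ith\Delta/2}\theta)(x-t\xi)$. Since $th\le h^{1/2}$, Taylor expansion in $th$ shows that it is $O(h^\infty)$ in $H^1$ outside $B(t\xi,1)$. Multiply it by $\chi(x-t\xi)$, where $\chi\in C_c^\infty(B(0,2))$ equals $1$ on the unit ball, and apply Duhamel's formula in $M$. This gives
$$\Bigl|\int e^{-its}\,d(m_\xi-m^0_\xi)(s)\Bigr|\le C_Nh^N|t| \tag{5.3}$$
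for $0\le t\le T$. By complex conjugation, (5.3) holds for $|t|\le T$.

We use Beurling's functions [Vaa]. They satisfy $b_-\le1_{(-\infty,0)}\le b_+$ and $b_+-b_-\le C(1+s^2)^{-1}$. Their derivatives are integrable and have Fourier transforms supported in $[-1,1]$. By (5.3) and Fourier inversion, $\int b_\pm(Ts)\,d(m_\xi-m_\xi^0)=O(h^\infty)$. Therefore
$$\bigl|(m_\xi-m_\xi^0)((-\infty,0))\bigr|\le C\int\frac{dm^0_\xi(s)}{1+T^2s^2}+O(h^\infty).$$

The measure $m_\xi^0$ is the image of $(2\pi)^{-d}|\hat\theta(v)|^2dv$ under $v\mapsto s=(|\xi+hv|^2-1)/2h$. The set $h|v|>\frac14$ has mass $O(h^\infty)$. On its complement, $\partial s/\partial|\xi|\ge1/(4h)$.

Since $T$ depends on $\xi$ only through $\omega$, integration over $\frac12\le|\xi|\le\frac32$ gives at most $Ch/T+O(h^\infty)$. Substituting in (5.2) and undoing the scaling proves the lemma. ∎

**Lemma 5.3.** *Under (NP), $\int\theta_i^2\mathcal R_\lambda=o(\lambda^{d-1})$ for each fixed $i$.*

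*Proof.* For a bounded interval $I$, consider the admissible family $\{u_j:s_j\in I\}$. It has $\mathsf f=0$, so Proposition 4.2 gives $j_\pm=|I|/2\pi$.

By the divergence theorem, $(|I|/2\pi)\,dq$ on $S^*M$ satisfies the same equation (3.4) as $\mu$. The difference of the two measures therefore annihilates every $V\mathsf a$. Integration along lines shows that every test function has this form near $\overline M$. Hence $\mu=(|I|/2\pi)\,dq$ on $S^*M$.

Put $F(\lambda)=\int\theta_i^2\mathcal R_\lambda$. The formula for $\mu$ shows that $F(\lambda+s)-F(\lambda)=o(\lambda^{d-1})$ for every fixed $s$. Extend $F$ to an odd function. By Lemma 5.2, $|F(\lambda)|\le C(1+|\lambda|)^{d-1}$.

By finite propagation speed for the wave equation, the Fourier transform of $F'$ vanishes near $0$. Choose an even Schwartz function $w$, of integral $1$, whose Fourier transform is supported there. Then $F*w$ is constant and odd, so it vanishes. Dominated convergence gives
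$$F(\lambda)=\int\bigl(F(\lambda)-F(\lambda+s)\bigr)w(s)\,ds=o(\lambda^{d-1}).\qquad∎$$

*Proof of Theorem 1.2.* For $\Xi\ge1$, put $\Theta=\sum_{w_i<\Xi h}\theta_i^2$. This function equals $1$ where $\gamma\le c\Xi h$ and vanishes where $\gamma\ge C\Xi h$. Summing over dyadic values of $w_i$ gives
$$\sum_{w_i\ge\Xi h}w_i^{d-1}(h/w_i)^{1/2}\le C\Xi^{-1/2}. \tag{5.4}$$
The heat kernel bound gives $|\mathcal R_\lambda|\le C\lambda^d$, so $\int\Theta|\mathcal R_\lambda|\le C\Xi\lambda^{d-1}$. Taking $\Xi=1$, part (i) follows from Lemmas 5.1 and 5.2 and (5.4).

Now assume (NP). Apply Lemma 5.3 to finitely many indices $i$, and Lemma 5.2 to the others. Since the series in Lemma 5.1 converges, we obtain
$$\limsup_{\lambda\to\infty}\lambda^{1-d}\Bigl|\int(1-\Theta)\mathcal R_\lambda\Bigr|\le C\Xi^{-1/2}. \tag{5.5}$$

It remains to treat the boundary layer. Let $y$ be a point of differentiability of $\Gamma$, and let $x$ lie in the tangent half-space at distance $s>0$ from its boundary. In any fixed ball, $h^{-1}(M-y)$ eventually lies between two half-spaces arbitrarily close to the tangent one. By domain monotonicity and the Gaussian bound, the rescaled Dirichlet heat kernels converge at $(x,x)$ to that of the half-space. The continuity theorem for Laplace transforms then gives
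$$h^d\mathcal R_\lambda(y+hx)\to\mathcal R_+(s)=-(2\pi)^{-d}\int_{|\xi|<1}\cos(2s\xi_d)\,d\xi .$$
Here $\mathcal R_+(s)=O(s^{-3/2})$, and
$$\int_0^\infty\mathcal R_+\,ds=-\tfrac14(2\pi)^{1-d}\omega_{d-1}=\kappa(-\infty).$$

Use a partition of unity near $\Gamma$, and in each chart write points as $(y',\varphi(y')+ht)$. Then $s=t/J(y')$, where $J=(1+|\nabla\varphi|^2)^{1/2}$ is the surface density. On the support of $\Theta$ we have $0<t<C\Xi$, so dominated convergence applies. It gives
$$\limsup_{\lambda\to\infty}\Bigl|\lambda^{1-d}\int\Theta\,\mathcal R_\lambda-\kappa(-\infty)\operatorname{vol}'(\Gamma)\Bigr|\le C\Xi^{-1/2}.$$
Combining this with (5.5) and letting $\Xi\to\infty$ proves part (ii). ∎
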